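\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}

\begin{document}

\title{Two-arm estimates and absence of critical percolation for Bernoulli percolation with a line of defects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider bond percolation on $\Z^d$, $d\ge3$, with parameter $q$ on a coordinate axis and the critical parameter $p_c$ everywhere else. We prove that there is $q>p_c$ for which all clusters are finite. The same holds for every set of defects of dimension less than $\min\{2,d/2\}$. The proof rests on a new estimate for the homogeneous critical model: its two-arm exponent is at least $\min\{2,d/2\}$.
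\end{abstract}

{\footnotesize Keywords: Inhomogeneous percolation; Line of defects; Two-arm exponent; Harris criterion}

\section{Introduction}

In Bernoulli bond percolation, the edges of a graph are declared \emph{open} or \emph{closed} independently, and one studies the components, or \emph{clusters}, of the open subgraph. On $\Z^d$ with a common parameter $p$, an infinite cluster appears once $p$ exceeds a threshold $p_c=p_c(d)$. This paper asks whether a low-dimensional perturbation can make the critical model percolate.

The basic example is a sublattice of defects. For $1\le s<d$, let $P_{p,q}$ give parameter $q$ to the edges of $\Z^s\times\{0\}^{d-s}$ and parameter $p$ to all other edges. Writing $o$ for the origin, put
\[
q_c(p)=\sup\{q: P_{p,q}(o\con\infty)=0\}.
\]
Madras, Schinazi and Schonmann~\cite{MSS} showed that a line of defects creates no infinite cluster in a subcritical bulk. Iliev, Janse van Rensburg and Madras~\cite{IJM} described the phase diagram for $s\ge2$. De Lima, Martineau, Sanna and Valesin~\cite{LMSV} proved a slab approximation for $p<p_c$, and uniqueness of the infinite cluster when $p\ne p_c$ or $s=d-1$.

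Much less is known when the bulk is critical, where the main question is whether $q_c(p_c)>p_c$. For a line, Zhang~\cite{Zh} proved that $q_c(p_c)=1$ when $d=2$, and Newman and Wu~\cite{NW} did so for large $d$. For large $d$ the latter also obtained $q_c(p_c)>p_c$ when $2\le s\le d-3$. The mean-field estimates behind such results are available for $d\ge11$~\cite{FH}. For $3\le d\le10$ we know of no case in which the inequality has been established.

As observed in~\cite{IJM}, it implies that the homogeneous model does not percolate at $p_c$. That statement was proved only in 2026~\cite{Le}, through an inequality conjectured by Kozma and Nitzan~\cite{KN}. See~\cite{Go} for an exposition, \cite{WY} for a second proof, and~\cite{Poly} for polynomial decay of the one-arm probability. These results do not decide the question, because $P_{p_c,q}$ is singular with respect to the critical measure. We settle it for a line, in every dimension.

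Let $|\cdot|$ be the supremum norm, $B_r(x)=\{y:|y-x|\le r\}$, $\partial B_r(x)=\{y:|y-x|=\lfloor r\rfloor\}$ and $B_r=B_r(o)$. An edge is \emph{in} a set if both its endpoints are. We say that a set of edges $\cD$ has \emph{dimension at most $s$} if there is $M$ such that, for all $1\le r\le n$, the endpoints of $\cD$ lying in any box of radius $n$ can be covered by $M(n/r)^s$ boxes of radius $r$.

\begin{thm}[Weak defects do not percolate]\label{thm:main}
Let $d\ge3$ and let $\cD$ have dimension at most $s<\min\{2,d/2\}$. There is $q>p_c$ such that percolation with parameter $q$ on $\cD$ and $p_c$ elsewhere has almost surely no infinite cluster. In particular, $q_c(p_c)>p_c$ for a line of defects.
\end{thm}

Let us explain the difficulty. Expanding in the defect edges with the BK inequality works when the two-point function is summable along $\cD$, and this is predicted to fail for a line in $\Z^3$. One has to use that an extra edge matters only if it joins two \emph{distinct} large clusters. Scaling theory accordingly predicts that the defect is irrelevant when $s$ is below the two-arm exponent $d-1/\nu$. The bound $\nu\ge2/d$ associated with the Harris criterion~\cite{Ha,CCFS} then suggests the range $s<d/2$. Theorem~\ref{thm:main} gives this whole range for $d=3,4$.

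Write $P$ for the homogeneous critical measure, and set
\[
\pi(r)=P(o\con\partial B_r),\qquad \pi(r,n)=P(B_r\con\partial B_n).
\]
Let $\pi_2(r,n)$ be the probability that the open edges in $B_n$ but not in $B_r$ form at least two clusters meeting both $B_r$ and $\partial B_n$. For $n\le r$, put $\pi_2(r,n)=1$.

\begin{thm}[Two-arm estimate]\label{thm:two}
Let $d\ge3$. If $a<2$ and $a\le d/2$, there is $C$ such that $\pi_2(1,n)\le Cn^{-a}$ for all $n\ge 1$.
\end{thm}

For comparison, the argument of Aizenman, Kesten and Newman~\cite{AKN} gives the exponent $1/2$. Cerf~\cite{Ce} improved it slightly, to $12/23$ for site percolation on $\Z^3$.

To prove Theorem~\ref{thm:main} we need the two-arm estimate for large inner boxes, with a uniform constant. This requires gluing clusters at bounded cost, which is impossible in high dimensions. We resolve this by a dichotomy between scales. Where $\pi$ decays quickly, the BK inequality suffices. Where it decays slowly, we prove estimates of the kind familiar from the plane. Call an integer $r\ge 1$ \emph{$(b,K)$-regular} if
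\[
\pi(\ell)\le K(r/\ell)^b\,\pi(r)\qquad\text{for all }0<\ell\le r.
\]
An \emph{environment} is a family of edge parameters $p_e\in[0,1]$, only finitely many of them nonzero. Its product measure is denoted by $\PP$. It is \emph{critical on} a set if $p_e=p_c$ for all edges in that set.

\begin{thm}[Regular scales]\label{thm:reg}
Let $d\ge3$, $0<b<1$ and $K\ge1$. There are $c>0$ and an integer $L\ge4$ such that the following hold for every $(b,K)$-regular $r$.
\begin{enumerate}
\item[(i)] $P(x\con y\text{ in }B_{Lr})\ge c\,\pi(r)^2$ for all $x,y\in B_{4r}$.
\item[(ii)] In every environment critical on $B_{Lr}$, for all finite sets $X,Y$ disjoint from $B_{4r}$ and all $v\in B_{3r}$,
\[
\PP(X\con v)\ge c\,\pi(r)\,\PP(X\con B_{2r}),\qquad
\PP(X\con Y)\ge c\,\PP(X\con B_{2r})\,\PP(Y\con B_{2r}).
\]
\item[(iii)] $\pi(2r,Lr)\le1/2$.
\end{enumerate}
\end{thm}

Properties of this type were used as hypotheses by Borgs, Chayes, Kesten and Spencer~\cite{BCKS} and by Basu and Sapozhnikov~\cite{BS}. For $d=3$, quasi-multiplicativity and scaling relations are the subject of the recent preprint~\cite{QM}. Theorem~\ref{thm:reg} overlaps with it in that dimension, and we claim no priority for such estimates on $\Z^3$. Our proofs do not use~\cite{QM}.

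Two questions remain open. We do not show that $q_c(p_c)=1$ for a line, and planes of defects lie just outside our range.

Section~\ref{sec:glue} proves a gluing inequality valid in any environment. Section~\ref{sec:reg} uses it to prove Theorem~\ref{thm:reg}. Section~\ref{sec:two} contains the two-arm estimates, and Section~\ref{sec:ren} contains the renormalization that proves Theorem~\ref{thm:main}.

\section{A gluing inequality}\label{sec:glue}

In the plane one can condition on a lowest crossing and then connect to it as if it were a deterministic open path. This section provides a substitute for that argument.

\subsection{General background}

We use the Harris and BK inequalities freely (see~\cite{Gr}). We also use Gladkov's inequality~\cite{Gl}, valid for bond percolation on any graph:
\begin{equation}\label{eq:gl}
\PP(x\con y\con z)^2\le 8\,\PP(x\con y)\,\PP(y\con z)\,\PP(x\con z).
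\end{equation}
Note that conditioning on the states of some edges turns an environment into another environment.

Fix a finite nonempty vertex set $X$. An \emph{$X$-cluster} is a finite subgraph $A$ of the lattice that contains $X$ and in which every vertex is joined to $X$. The open cluster $\cC(X)$ is one. Given $z\in A$, let $f_0,\dots,f_{k-1}$ be the edges whose removal separates $z$ from $X$ in $A$, listed starting from $X$. Let $A_j$ be the part of $A$ still joined to $X$ when $f_j$ is removed, and let $A_k=A$. We call $A_0\subset\dots\subset A_k$ the \emph{chain} of $(A,z)$. For $j<k$, the only edge of $A$ leaving $A_j$ is $f_j$.

A \emph{rule} is a random map $\Gamma$, independent of the percolation, that assigns to each $X$-cluster a subset of its vertices. An index $j$ of a chain is a \emph{change} if $\Gamma(A_j)\neq\varnothing$ and either $j=0$ or $\Gamma(A_j)\ne\Gamma(A_{j-1})$. The rule is \emph{$D$-stable} if the expected number of changes along each chain is at most $D$.

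Here is the main example. Fix $X'\subset X$, a target set $Z$ and a region $V$. Give the edges i.i.d.\ uniform labels, and work in the subgraph of $A$ induced by $V$. The \emph{word} of a vertex joined to $X'$ is the sequence of labels of the edges separating it from $X'$. A self-avoiding path is \emph{admissible} if it meets $X'$ exactly at its first vertex and $Z$ exactly at its last. The \emph{canonical path} is the admissible path whose last vertex has the lexicographically smallest word. A prefix counts as smaller, and ties are broken by an independent uniform ordering of paths. If there is no admissible path, the rule returns $\varnothing$.

\begin{lem}\label{lem:can}
The canonical path is a $2$-stable rule.
\end{lem}

\begin{proof}
Along a chain, the word of a vertex never changes once it is defined. Let $j_1<j_2<\cdots$ be the indices at which new admissible paths appear. Let $z_i\in A_{j_i}\setminus A_{j_i-1}$ be the end of one of them, where $A_{-1}=\varnothing$.

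Suppose that $j_m$ is a change, with $m\ge2$. The separating edges of the chosen endpoint begin with the list $S$ of edges separating the far end of $f_{j_m-1}$ from $X'$. For $i<m$, the list of $z_i$ contains the $f_j$ with $j<j_i$, but not $f_{j_i}$. It is not a prefix of $S$, since otherwise $z_i$ would be preferred. Hence the two lists first differ at a pair of edges that both start in $A_{j_i}\setminus A_{j_i-1}$, and the edge from $S$ must have the smaller label. These $m-1$ pairs are disjoint and do not depend on the labels. So $j_m$ is a change with probability at most $2^{1-m}$, and these bounds sum to $2$.
\end{proof}

We say that $x$ has an \emph{$\ell$-arm} if $x\con\partial B_\ell(x)$. Its \emph{canonical $\ell$-arm} is the canonical path with $X'=\{x\}$, $Z=\partial B_\ell(x)$ and $V=B_\ell(x)$. Let $Q_\ell$ be the law under $P$ of the canonical $\ell$-arm of $o$, given that it exists. This law is invariant under the lattice symmetries fixing $o$.

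\subsection{Connecting to a selected set}

The next proof uses an exploration martingale, in the tradition of~\cite{AKN}. It was suggested by the separation inequality of Wu and Yang~\cite{WY}.

\begin{prop}\label{prop:glue}
Let $\Gamma$ be a $D$-stable rule, and let $v$ be a vertex such that $\Gamma(A)=\varnothing$ whenever $v\notin A$ (for instance, $v\in X$). For a finite set $Y$, put $h_Y(S)=\PP(S\con Y)$. In any environment,
\[
\PP(X\con Y,\ X\con v)\ge\frac1{8D+1}\,\EE\big[h_Y(\Gamma(\cC(X)))\big].
\]
\end{prop}

\begin{proof}
The event $\{X\con Y\}$ contributes at most $\PP(X\con Y,X\con v)$ to the expectation. It remains to bound the contribution of $\{X\ncon Y\}$, so assume $X\cap Y=\varnothing$. We condition on $\Gamma$.

Explore $\cC(Y)$ one edge at a time. At step $t$, reveal the first unrevealed edge $e_t$ with exactly one endpoint in the part of $\cC(Y)$ found so far, and call its other endpoint $y_t$.

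Fix an $X$-cluster $A$ disjoint from $Y$. Let $N_t$ be the probability of $\{Y\con\Gamma(A)\}$ when the first $t$ revealed edges are frozen and the others have law $\PP$. Then
\[
N_t-N_{t-1}=(\omega(e_t)-p_{e_t})\,I_t ,
\]
where $\omega$ is the configuration and $I_t\in[0,1]$ depends only on $\Gamma(A)$ and the first $t-1$ steps. Put
\[
\Lambda^A_t=\sum_{i\le t}p_{e_i}I_i\one\{y_i\in A\}.
\]
Let $T=T(A)$ be the first time at which $\Lambda^A_t\ge1$ or the exploration ends.

Let $\PP^A$ be obtained from $\PP$ by closing all edges touching $A$. Under $\PP^A$, the process $M_t=N_t+\Lambda^A_t$ is a martingale, with values in $[0,3]$ up to time $T$. At that time either $N_T=0$ or $\Lambda_T^A\ge1$, so $N_T\le\Lambda^A_T$. Hence $h_Y(\Gamma(A))=N_0\le2\EE^A\Lambda^A_T$. Given $\cC(X)=A$, the exploration has the same law as under $\PP^A$. Writing $\cC=\cC(X)$, we get
\begin{equation}\label{eq:g1}
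\EE[h_Y(\Gamma(\cC));X\ncon Y]\le2\,\EE[\Lambda^{\cC}_{T(\cC)};X\ncon Y].
\end{equation}

Next let $w\notin A$ and $E=\{w\con Y\}$. Conditioning on the past at each step gives
\[
\EE^A[(M_T-M_0)\one_E]=\EE^A\sum_{t\le T}p_{e_t}I_t\one\{y_t\notin A,\ e_t\text{ is closed and pivotal for }E\}.
\]
Consequently
\begin{equation}\label{eq:g2}
\EE^A\sum_{t\le T}p_{e_t}I_t\one\{y_t\con w,\ w\ncon Y\}\le3\,\PP^A(w\con Y).
\end{equation}

Let $f$ be an edge from $z\in A$ to $w\notin A$. Call $(A,f)$ \emph{fresh} if the last index of the chain of $(A,z)$ is a change. Set
\[
\rho(A,f)=\PP(\cC(X)=A\text{ after closing }f)\;p_f\;\PP^A(w\con Y).
\]
This is the probability that $f$ is open and pivotal for $\{X\con Y\}$, with $A$ on the side of $X$. On $\{X\con Y\}$, the $X$-sides of the successive pivotal edges form a chain, and this chain has no change unless $X\con v$. After averaging over $\Gamma$, the sum of $\rho$ over fresh pairs is therefore at most $D\,\PP(X\con Y,X\con v)$.

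Consider now a nonzero term of $\Lambda^{\cC}_{T(\cC)}$, with index $t$, on the event $\{X\ncon Y\}$. Take the chain $A_0,\dots,A_k$ of $(\cC,y_t)$, put $f_k=e_t$, and let $j$ be the last change. Charge the term to the fresh pair $(A_j,f_j)$. We bound the expected charge to a given pair $(A,f)$.

Terms with $j=k$ are at most $p_f$ and require $\cC=A$ and $w\con Y$. They contribute at most $\rho(A,f)$.

Terms with $j<k$ require that $f$ be open, that closing it leave the cluster $A$, and that $\Gamma(\cC)=\Gamma(A)$. The first two conditions concern only edges touching $A$. Closing those edges does not alter the exploration, and afterwards $y_t\con w$ and $w\ncon Y$. Moreover $\Lambda^A\le\Lambda^{\cC}$, so $t\le T(A)$. By~\eqref{eq:g2}, these terms contribute at most $3\rho(A,f)$.

Thus the right side of~\eqref{eq:g1}, averaged over $\Gamma$, is at most $8D\,\PP(X\con Y,X\con v)$.
\end{proof}

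\section{Critical percolation at regular scales}\label{sec:reg}

Throughout this section $r$ is $(b,K)$-regular, and we fix $b<\beta<\alpha<1$. Constants $c,C$ depend only on $d,b,K$ and these choices. We call a scale \emph{regular} if it is $(\beta,C)$-regular. This includes every integer in $[cr,r]$. Parts (i) and (ii) of Theorem~\ref{thm:reg} follow from the Harris inequality when $r$ is bounded, so in proving them we take $r$ large.

\subsection{Technical lemmas}

A probability measure $\mu$ on $\Z^d$ is \emph{$\ell$-spread} if $\mu(B_t(x))\le C(t/\ell)^\alpha$ for all $x$ and all $t\ge1$. Put $k_\ell(v,w)=\pi(\min\{\ell,|v-w|/2\})$. If $\ell$ is regular and $\mu$ is $\ell$-spread, a sum over dyadic distances gives
\begin{equation}\label{eq:en}
\sup_v\sum_w\mu(w)k_\ell(v,w)\le C\pi(\ell).
\end{equation}
In particular, $\mu(w)\le C\pi(\ell)$ for all $w$.

Suppose that the environment is critical on $B_\ell(v)$ and $B_\ell(w)$, and that $Y$ is either a single vertex or at distance at least $\ell$ from $v$ and $w$. Then
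\begin{equation}\label{eq:tri}
\PP(v\con Y,\ w\con Y)\le k_\ell(v,w)\,[\PP(v\con Y)+\PP(w\con Y)].
\end{equation}
Indeed, take an open path from $v$ to $Y$, and follow one from $w$ until it meets that path or $Y$. One of $v,w$ then has an arm of length $\min\{\ell,|v-w|/2\}$ disjoint from a connection of the other to $Y$, and BK applies.

Similarly, for regular $\ell$,
\begin{equation}\label{eq:pair}
P(v\text{ and }w\text{ have $\ell$-arms})\le C\pi(\ell)\,k_\ell(v,w).
\end{equation}
For $|v-w|>\ell/4$ this follows from independence. Otherwise it follows from~\eqref{eq:tri} at scale $\ell/8$, with $Y=\partial B_{\ell/2}(v)$.

By~\eqref{eq:en} and~\eqref{eq:tri}, the second moment method yields the following.

\begin{lem}\label{lem:hit}
Let $\ell$ be regular and let $\mu$ be $\ell$-spread, with support $S$. Suppose that the environment is critical within distance $\ell$ of $S$, and that $Y$ is a single vertex or at distance at least $\ell$ from $S$. Then
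\[
\PP(S\con Y)\ge\frac c{\pi(\ell)}\sum_w\mu(w)\,\PP(w\con Y).
\]
\end{lem}

For a path $\gamma$ that reaches distance $\ell$ from its start, let $\mu_\gamma$ be uniform on its first vertices at distances $1,\dots,\ell$ from the start. This measure is $\ell$-spread. Let $W_\ell$ have law $\int\mu_\gamma\,Q_\ell(d\gamma)$. It is invariant under lattice symmetries, and $|W_\ell|$ is uniform on $\{1,\dots,\ell\}$.

Fix $y$ and put $u(x)=\PP(x\con y)$. Proposition~\ref{prop:glue}, applied to the canonical $r$-arm of $x$, and Lemma~\ref{lem:hit} give
\begin{equation}\label{eq:mean}
u(x)\ \ge\ c\,\pi(r)\int h_y(x+\gamma)\,Q_r(d\gamma)\ \ge\ c'\,\EE\,u(x+W_r),
\end{equation}
provided that the environment is critical on $B_{2r}(x)$.

We need a second measure on paths, one that branches at every scale. Fix a multiple $\lambda$ of $5$ with $\lambda/5\ge\lambda^\alpha$. A \emph{piece of level $j$} is a path from a vertex $x$, stopped on reaching $\partial B_{\lambda^j}(x)$. For $j\ge1$ it has $\lambda/5$ \emph{children}. The $i$-th child, $0\le i<\lambda/5$, is the subpiece of level $j-1$ starting at the first vertex at distance $5i\lambda^{j-1}$ from $x$. The boxes of radius $2\lambda^{j-1}$ around these starting points are disjoint and lie in $B_{\lambda^j}(x)$.

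For a piece $\zeta$ of level $n$, let $\nu_\zeta$ be the law of the starting point of a uniformly chosen descendant of level $0$. This measure is $\lambda^n$-spread. The next lemma says that convolution with it fills a fixed fraction of any entropy deficit. Adding up entropy gains over scales is an idea from the theory of self-similar measures~\cite{Ho,Va}.

\begin{lem}\label{lem:ent}
There is $c_0\in(0,1)$ with the following property. Let $r=\lambda^n$, let $\zeta$ have law $Q_r$, and let $W$ have conditional law $\nu_\zeta$. For every independent, finitely supported random vector $U\in\Z^d$, the Shannon entropy satisfies
\[
\Ent(U-W\mid\zeta)\ge(1-c_0)\Ent(U)+c_0\,d\log r-C.
\]
\end{lem}

\begin{proof}
Let $\vartheta\in(0,1)$ be a small constant and put $L_j=\lambda^j/\vartheta$. Let $V_0,V_1,\dots$ be independent, where $V_j$ has density $\phi_j(x)$ proportional to $\exp(-\sqrt{1+\|x/L_j\|_2^2}\,)$ on $\mathbb R^d$. Let $g_j$ be the density of $U+V_0+\dots+V_j$. Then $\log g_j$ is $L_j^{-1}$-Lipschitz, so
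\[
J_j:=L_j^2\int\|\nabla g_j\|_2^2/g_j\le1.
\]
Since $\nabla^2g_j=\nabla g_{j-1}*\nabla\phi_j$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:hess}
L_j^4\int\|\nabla^2g_j\|_2^2/g_j\le CJ_{j-1}.
\end{equation}

The relative entropy of $g_j(\cdot-v)$ with respect to $g_j$ is at most
\[
C(1+|v|/L_j)\int\Big(\sqrt{g_j(\cdot-v)}-\sqrt{g_j}\Big)^2\le C(1+|v|/L_j)(|v|/L_j)^2J_j .
\]
Its average over $v=V_{j+1}$ bounds the increase in differential entropy from $g_j$ to $g_{j+1}$. The differential entropy of $g_0$ is at most $\Ent(U)+C_\vartheta$, and that of $g_n$ is at least $d\log r-C$. Therefore
\begin{equation}\label{eq:def}
d\log r-\Ent(U)\le C_\vartheta+C\sum_{j=1}^nJ_j.
\end{equation}

On the other hand, $\Ent(U-W\mid\zeta)-\Ent(U)$ is the mutual information of $W$ and $U-W$ given $\zeta$. By the chain rule it equals $\sum_{j=1}^n\mathsf I_j$. Here $\mathsf I_j$ is the mutual information between $U-W$ and the choice of child at level $j$, given $\zeta$ and the chosen piece of level $j$. Adding $V_0+\dots+V_j$ to $U-W$ can only decrease it.

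Translate that piece to start at $o$, and let $\nu_0,\nu_1$ be the measures of its first two children. Put $G_i=\sum_w\nu_i(w)g_j(\cdot+w)$, so that $G_i\le Cg_j$. Relative entropy dominates squared Hellinger distance, whence
\[
\mathsf I_j\ge c\,\EE\int(G_0-G_1)^2/g_j .
\]
By Taylor's formula, $G_0-G_1$ equals $m\cdot\nabla g_j$ plus an error, where $m$ is the difference of the barycentres of $\nu_0$ and $\nu_1$. By~\eqref{eq:hess}, the squared norm of the error in $L^2(1/g_j)$ is at most $C\vartheta^4J_{j-1}$. We have $|m|\ge3\lambda^{j-1}$, and the law of $m$ is invariant under lattice symmetries. Hence
\[
\mathsf I_j\ge c\vartheta^2J_j-C\vartheta^4J_{j-1},
\]
with $c,C$ independent of $\vartheta$. Fix $\vartheta$ small, sum over $j$, and use~\eqref{eq:def}.
\end{proof}

\subsection{The two-point function on a set of positive density}

\begin{prop}\label{prop:avg}
There are constants $\delta>0$ and $L_1$, and a set $S\subset B_{L_1r}\setminus B_{\delta r}$ with $|S|\ge cr^d$, such that $P(o\con z\text{ in }B_{L_1r})\ge c\,\pi(r)^2$ for all $z\in S$.
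\end{prop}

The idea is to thicken a cluster by a short random path. Proposition~\ref{prop:glue} shows that thickening again by a long path has a bounded effect. By Lemma~\ref{lem:ent}, this is possible only if the thickened cluster already has positive density.

\begin{proof}
We may assume that $r$ is a power of $\lambda$. Put $k=\lceil2d^{3/2}\rceil$. Take the environment that is critical on $B_{d(k+9)r}$ and zero elsewhere. Let $\cC=\cC(o)$, $u(x)=\PP(o\con x)$ and $\chi=\sum_{x\in B_{kr}}u(x)$.

\emph{Step 1: doubling.} If $\|x\|_2\ge kr$ and $r/2\le|w|\le r$, some lattice symmetry $\sigma$ satisfies $x\cdot\sigma w\ge r\|x\|_2/(2\sqrt d)$. Then $\|x-\sigma w\|_2\le\|x\|_2-r/(4\sqrt d)$. Sum~\eqref{eq:mean} over a Euclidean ball centred at $o$, of radius between $kr$ and $\sqrt d(k+3)r$. It follows that increasing the radius by $r/(4\sqrt d)$ multiplies the sum of $u$ by at most $C$. Iterating,
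\begin{equation}\label{eq:dbl}
\sum_{x\in B_{(k+3)r}}u(x)\le C\chi .
\end{equation}

\emph{Step 2: thickening.} Let $R_0$ be a large power of $\lambda$, chosen in Step 3. Until then, no constant depends on it. Let $\ell$ maximize $\ell^\beta\pi(\ell)$ among the powers of $\lambda$ in $[1,r/R_0]$. Then $\ell$ is regular, uniformly in $R_0$. Since $r$ is $(b,K)$-regular, we also have $(r/\ell)^{\beta-b}\le KR_0^\beta$.

For a path $\gamma$ from $o$ to $\partial B_\ell$, define
\[
F_\gamma(y)=\min\Big\{1,\frac{\mu_\gamma(\cC-y)}{C_1\pi(\ell)}\Big\}\one\{y\in B_{(k+1)r}\}.
\]
By~\eqref{eq:en} and~\eqref{eq:tri}, $\EE[\mu_\gamma(\cC-y)^2]\le C\pi(\ell)\,\EE\mu_\gamma(\cC-y)$. Use $\min\{1,t\}\ge t-t^2$ and~\eqref{eq:dbl}. For a large constant $C_1\ge1$ and every $\gamma$, we obtain
\begin{equation}\label{eq:mass}
c\chi/\pi(\ell)\le\EE\sum_yF_\gamma(y)\le C\chi/\pi(\ell).
\end{equation}
Put $F=\int F_\gamma\,Q_\ell(d\gamma)$ and $\Sigma=\sum_yF(y)$. These are functions of $\cC$, with
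\begin{equation}\label{eq:sig}
F\le1,\qquad \Sigma\le|\cC\cap B_{(k+2)r}|/\pi(\ell).
\end{equation}
For an independent $\zeta$ of law $Q_r$, put $f(y)=\sum_w\nu_\zeta(w)F(y+w)$. This function has total mass $\Sigma$ and is supported in $B_{(k+2)r}$.

\emph{Step 3: most of the mass of $f$ lies where $f$ is not small.} Fix $\zeta$ and $y\in B_{(k+2)r}$. Write $\nu_\zeta=R^{-1}\sum_{i=1}^R\nu_i$, where the $\nu_i$ belong to the descendants of $\zeta$ of size $\ell$. Then $R\ge(r/\ell)^\alpha$, and each $\nu_i$ is $\ell$-spread. Let $\kappa>0$ be small. For each $i$, mark each vertex $y+w$ independently with probability $\kappa\nu_i(w)/\pi(\ell)\le1$.

We define a rule for $X=y+\zeta$. If exactly one marked vertex of the $i$-th piece has an $\ell$-arm, let the $i$-th \emph{tooth} be its canonical $\ell$-arm. Otherwise that tooth is empty. The rule returns the union of the teeth. Different teeth depend on disjoint boxes of radius $2\ell$, so they are independent.

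This rule is $4$-stable. Along a chain, every new path from $X$ uses $f_0$, so only the tooth whose box contains $f_0$ can vary. The set of its marked vertices with arms increases. Hence the tooth is first empty, then the canonical arm of a fixed vertex, then empty again, with some of these phases possibly absent. Lemma~\ref{lem:can} gives the claim.

The probability that the $i$-th tooth is $y+w+\gamma$ equals $\kappa\nu_i(w)Q_\ell(\gamma)\varphi(w,\gamma)$. Here $\varphi$ is the conditional probability that no other marked vertex of the piece has an arm, and it does not depend on $y$. By~\eqref{eq:pair} and~\eqref{eq:en},
\[
\int(1-\varphi(w,\gamma))\,Q_\ell(d\gamma)\le C\kappa .
\]
Set
\[
f'(y)=\sum_w\nu_\zeta(w)\int\varphi(w,\gamma)F_\gamma(y+w)\,Q_\ell(d\gamma).
\]
Then $f'\le f$, and~\eqref{eq:mass} gives $\EE\sum_y(f-f')(y)\le C\kappa\,\EE\Sigma$.

Sample the teeth independently of $\cC$. Since $F_\gamma(x)\le\one\{(x+\gamma)\cap\cC\ne\varnothing\}$, the conditional probability given $\cC$ that some tooth meets $\cC$ is at least $1-e^{-\kappa Rf'(y)}$. Proposition~\ref{prop:glue} therefore gives
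\[
h_o(y+\zeta)\ge c\,\EE[\min\{1,\kappa Rf'(y)\}\mid\zeta].
\]
Insert this in the first inequality of~\eqref{eq:mean} and sum over $y$. By~\eqref{eq:dbl}, \eqref{eq:mass} and the regularity of $r$,
\[
\EE\sum_y\min\{1,\kappa Rf'(y)\}\le C\chi/\pi(r)\le C(r/\ell)^b\,\EE\Sigma .
\]
With $h=1/(\kappa R)$, it follows that
\begin{equation}\label{eq:heavy}
\EE\sum_y\min\{h,f(y)\}\le C\big(\kappa+\kappa^{-1}R_0^{\,b-\alpha}\big)\EE\Sigma\le\frac{c_0}4\,\EE\Sigma ,
\end{equation}
once we fix $\kappa$ small and then $R_0$ large. We may assume $h\le1$. Since $r/\ell$ is now bounded, $h\ge c$.

\emph{Step 4: entropy.} Bias the law of $\cC$ by $\Sigma$. By~\eqref{eq:heavy} and Markov's inequality, with probability at least $1/2$,
\[
\EE\Big[\sum_y\min\{h,f(y)\}\Bigm|\cC\Big]\le c_0\Sigma/2 .
\]
Fix such a cluster. Let $U$ have law $F/\Sigma$, and put $\Delta=\log(|B_{(k+2)r}|/\Sigma)\ge0$. As $F\le1$, we have $\Ent(U)\ge\log\Sigma$. Lemma~\ref{lem:ent} gives
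\[
\Ent(U-W\mid\zeta)\ge\log\Sigma+c_0\Delta-C.
\]
Given $\zeta$, the vector $U-W$ has law $f/\Sigma$. The set $\{f>h\}$ has at most $\Sigma/h$ points, and $U-W$ falls outside it with probability at most $c_0/2$ on average over $\zeta$. Hence
\[
\Ent(U-W\mid\zeta)\le\log\Sigma+c_0\Delta/2+\log(2/h).
\]
So $\Delta\le C$, that is, $\Sigma\ge cr^d$. We have shown that $\EE\Sigma^2\ge cr^d\,\EE\Sigma$.

Write $B=B_{(k+2)r}$. By~\eqref{eq:mass}, \eqref{eq:sig} and~\eqref{eq:gl},
\[
cr^d\pi(r)\chi\le\EE|\cC\cap B|^2\le\sqrt8\sum_{v\in B}u(v)\sum_{w\in B}\PP(v\con w)^{1/2}.
\]
By~\eqref{eq:dbl}, the inner sum is at least $cr^d\pi(r)$ for some $v$. Its terms are at most $\pi(|v-w|/2)$. Those with $|v-w|\le\delta r$ thus add up to at most $C\delta^{d-b}r^d\pi(r)$, and each of the others is at most $C_\delta\pi(r)$. For small $\delta$, at least $cr^d$ of the latter must exceed $c\pi(r)$. Translating by $-v$ completes the proof.
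\end{proof}

\subsection{Proof of Theorem~\ref{thm:reg}: parts (i) and (ii)}

We first bound the oscillation of the logarithm of the two-point function, as in Moser's proof of the Harnack inequality~\cite{Mo}. Take the environment that is critical on $B_{Lr}$ and zero elsewhere. The constant $L$ is large enough for this box to contain the boundedly many boxes used below. Fix $x,y\in B_{4r}$, and put $u(v)=\PP(v\con y)$ and $g=\log u$. Define
\[
\omega_k(z)=r^{-d}\sum_{v\in B_{kr}}|g(v+z)-g(v)|,
\qquad\text{so that}\qquad
\omega_k(z+z')\le\omega_k(z)+\omega_{k+|z|/r}(z').
\]
By~\eqref{eq:mean}, $\EE\exp(g(v+W_r)-g(v))\le C$. Since $W_r$ is symmetric, $\EE\,\omega_k(W_r)\le C_k$.

Let $e$ be a unit vector of the lattice. The vector $2|W_r|e$ is a sum of two images of $W_r$ under lattice symmetries. Hence the average of $\omega_k(2je)$ over $1\le j\le r$ is at most $C_k$. For an integer $0\le t\le r/2$, write $2te=2(j+t)e-2je$ and average over $j\le r/2$. This gives $\omega_k(2te)\le C_k$. The Harris inequality gives $\omega_k(e)\le C_k$. Therefore $\omega_k(z)\le C_k$ for all $|z|\le2kr$.

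Take $k=L_1+5$. By Proposition~\ref{prop:avg}, $g\ge\log\pi(r)^2-C$ on $y+S$, a set of positive density in $B_{kr}$. The oscillation bound then yields
\[
r^{-d}\sum_{v\in B_{kr}}\big(\log\pi(r)^2-g(v)\big)_+\le C.
\]
Put $\rho=\lfloor\delta r/2\rfloor$. Averaging over $x+S$, we find $z\in x+S$ with $|z-y|\ge cr$ and
\[
\EE\big(\log\pi(r)^2-g(z+W_\rho)\big)_+\le C.
\]

For $t\in(0,1)$, call a path $\gamma$ from $o$ to $\partial B_\rho$ \emph{bad} if $\sum_w\mu_\gamma(w)u(z+w)<t\,\pi(r)^2$. By the inequalities of Jensen and Markov, $Q_\rho(\text{bad})\le C/\log(1/t)$. The event that $x$ has a $\rho$-arm is independent of the edges in $B_\rho(z)$. So the probability that $z\con x$ and the canonical $\rho$-arm of $z$ is a translate of a bad path is at most $C\pi(r)^2/\log(1/t)$. For a small constant $t$, this is less than half of $\PP(z\con x)$.

Apply Proposition~\ref{prop:glue} with $X=\{z\}$ and $Y=\{y\}$. Use the rule that returns the canonical $\rho$-arm of $z$ if the cluster contains $x$, and $\varnothing$ otherwise. It is $2$-stable. With Lemma~\ref{lem:hit}, we get
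\[
\PP(x\con z\con y)\ge c\,\pi(r)^3.
\]
Both $\PP(z\con x)$ and $\PP(z\con y)$ are at most $C\pi(r)^2$. Hence~\eqref{eq:gl} gives $\PP(x\con y)\ge c\,\pi(r)^2$, which is~(i).

For (ii), every path from $X$ to $B_{2r}$ carries an $r$-spread measure $\mu$ supported in $B_{3r}$, obtained by following the path backwards from its end. By (i) and Lemma~\ref{lem:hit}, the support of $\mu$ is connected to $v$ with probability at least $c\,\pi(r)$. Proposition~\ref{prop:glue}, for the canonical path from $X$ to $B_{2r}$, gives the first inequality.

That inequality applied to $Y$, together with Lemma~\ref{lem:hit}, shows that the support of $\mu$ is connected to $Y$ with probability at least $c\,\PP(Y\con B_{2r})$. Proposition~\ref{prop:glue} now gives the second inequality.\qed

\medskip
We record two consequences. Taking $|x-y|=8r$ in (i) gives $\pi(4r)\ge c\,\pi(r)$. Thus any bounded multiple of $r$ is $(b,C)$-regular. Taking $X=\partial B_n$ in (ii) gives
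\begin{equation}\label{eq:qm}
\pi(n)\ge c\,\pi(r)\,\pi(2r,n)\qquad\text{for all }n\ge r.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:reg}: part (iii)}

Suppose that $\pi(2r,Lr)>1/2$ along a sequence of $(b,K)$-regular scales, with $L\to\infty$. We show that some $p<p_c$ percolates.

By~\eqref{eq:qm}, $\pi(Lr)\ge c\,\pi(r)$, so all integers in $[r,Lr]$ are $(b,C)$-regular. Let $L_*$ be the constant of parts (i) and (ii) for these scales. By the pigeonhole principle we may pass to subintervals and assume that
\[
L\to\infty,\qquad \pi(Lr)/\pi(r)\to1.
\]
Fix a large integer $R$, and put $\rho=\lfloor\sqrt L\,r\rfloor$, $n=R\rho$ and $m=\lfloor n/\log^2R\rfloor$. Below, $o(1)$ refers to $L\to\infty$ with $R$ fixed. The constants do not depend on $R$.

\emph{Step 1: representatives.} For $x\in\rho\Z^d$, choose $v_x$ uniformly among the vertices of $B_{\rho/4}(x)$ having an $r$-arm. If there is none, put $v_x=x$. The number of such vertices has mean of order $\rho^d\pi(r)$. By~\eqref{eq:pair}, its variance is at most $C\rho^dr^d\pi(r)^2$. Since $\pi(Lr)/\pi(r)\to1$, the vertex $v_x$ has an $Lr$-arm with probability $1-o(1)$.

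Fix a unit vector $e$ of the lattice, and write $x'=x+\rho e$. Let $\cG_x$ be generated by $v_x$, $v_{x'}$ and the edges in $B_{2\rho}(x)$. Let
\[
E_x=\{v_x\con v_{x'}\text{ in }B_{4\rho}(x)\}.
\]
We claim that, with probability $1-o(1)$,
\begin{equation}\label{eq:cond}
P(E_x\mid\cG_x)\ge c.
\end{equation}

Work in the conditional environment on $B_{4\rho}(x)$, and put $\ell=\lfloor\rho/(2L_*)\rfloor$. With probability $1-o(1)$, each $v\in\{v_x,v_{x'}\}$ reaches $\partial B_{3\rho}(x)$ with conditional probability at least $1/2$. It then reaches some box $B_{2\ell}(z)$ centred on this sphere with probability at least $c$. If $z'$ lies on the sphere and $|z-z'|\le\ell$, then BK and (ii) give
\[
\PP(v\con B_{2\ell}(z'))\ge\PP(v\con z')/\pi(\ell)\ge c\,\PP(v\con B_{2\ell}(z)).
\]
After boundedly many such moves, both vertices reach the same box with probability at least $c$. The second inequality of (ii) proves~\eqref{eq:cond}.

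\emph{Step 2: long clusters have large volume.} Colour each vertex green independently with probability $1/(m^d\pi(m))$. For $t\ge m$, the number of green vertices with $m$-arms in a box of radius $t$ has second moment at most $C(t/m)^{2d}$, by~\eqref{eq:pair}.

Let $\gamma$ be a fixed path from a vertex $z$ to $\partial B_m(z)$. By (i) and Lemma~\ref{lem:hit}, each vertex of $B_{3m}(z)\setminus B_{2m}(z)$ is joined to $\gamma$ in $B_{L_*m}(z)$ with probability at least $c\,\pi(m)$. By the second moment method, $\gamma$ is joined there to a green vertex with probability at least $c$.

Divide $B_n(x)\setminus B_{2\rho}(x)$ into at least $c\log^2R$ concentric annuli of width $3L_*m$. Consider one of them, freeze everything it surrounds, and delete everything outside it. Let $t$ be the conditional probability that $v_x$ reaches its outer boundary. Apply Proposition~\ref{prop:glue} with $Y$ the set of green vertices of the annulus, and average over $Y$. It shows that $v_x$ reaches a green vertex with probability at least $ct$. So $v_x$ crosses the annulus without reaching one with probability at most $\min\{t,1-ct\}\le1/(1+c)$.

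Call $v_x$ or $v_{x'}$ \emph{rich} if it is joined inside $B_n(x)$ both to $\partial B_n(x)$ and to a green vertex. Iterating over the annuli, each of the two fails to be rich with probability at most $e^{-c\log^2R}+o(1)$.

\emph{Step 3: neighbouring representatives are connected.} Let $D_x$ be the event that $v_x$ and $v_{x'}$ are rich but not connected in $B_{3n}(x)$. For the configuration in $B_{2n}$, set
\[
\Psi=\sum_{A}\big(\#\{\text{green vertices of }A\}-1\big)_+ ,
\]
the sum being over clusters of diameter at least $2m$. This function is increasing, and $E\Psi^2\le C(\log R)^{4d}$.

Let $x\in B_n$, and condition on $\cG_x$ and the colours. By the Harris inequality, the configuration can be coupled below one that is further conditioned on $E_x$. When the lower configuration lies in $D_x$, passing to the upper one increases $\Psi$ by at least $1$. With $\xi_x=\one_{E_x}-P(E_x\mid\cG_x)$, the bound~\eqref{eq:cond} therefore gives
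\[
E[\Psi\xi_x]\ge c\,P(D_o)-o(1).
\]
The variables $\xi_x$, for $x\in B_n\cap10\rho\Z^d$, are independent, centred and bounded by $1$. Summing and applying Cauchy--Schwarz, we get $P(D_o)\le CR^{-d/2}(\log R)^{2d}+o(1)$. Hence
\[
P(v_x\ncon v_{x'}\text{ in }B_{3n}(x))\le CR^{-d/2}(\log R)^{2d}+2e^{-c\log^2R}+o(1).
\]

Declare an edge of $n\Z^d$ good if all $R$ consecutive pairs of representatives along it are connected in this way. The range of dependence is bounded independently of $R$ and $L$. Since $d/2>1$, the probability of a good edge is as close to $1$ as we wish when $R$, and then $L$, is large. Each of these events depends on finitely many edges, so the same is true at some $p<p_c$. The good edges then percolate by~\cite{LSS}, which yields an infinite open cluster at $p$. This is a contradiction.\qed

\begin{rem}\label{rem:theta}
Part (iii) contains the known fact that $P(o\con\infty)=0$. Otherwise all scales would be $(b,K)$-regular for a single $K$, and $\pi(2r,Lr)$ would tend to $1$.
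\end{rem}

\section{Two-arm estimates}\label{sec:two}

The following is a block version of the fluctuation argument of~\cite{AKN,CCFS}.

\begin{prop}\label{prop:akn}
If $r\le n$ are $(b,K)$-regular and $L$ is as in Theorem~\ref{thm:reg}, then
\[
\pi_2(2r,2Ln)\le C(r/n)^{d/2}.
\]
\end{prop}

\begin{proof}
We may assume that $n/r$ is large. Let $U$ be the number of clusters of the configuration $\omega$ in $B_{Ln}$ that meet both $B_n$ and $\partial B_{Ln}$. By (iii) and BK, $P(U\ge k)\le2^{-k}$. Also, $U$ is a decreasing function of the edges in $B_n$.

Take $x$ with $B_{3Lr}(x)\subset B_n$, and let $G_x=\{B_{Lr}(x)\ncon\partial B_{3Lr}(x)\}$. Covering $B_{Lr}(x)$ by boxes of radius $2r$, part (iii) and the Harris inequality give $P(G_x)\ge c$. Let $\omega^\circ$ be $\omega$ with the edges in $B_{Lr}(x)$ closed. On $G_x$ we have $U(\omega)=U(\omega^\circ)$. By the Harris inequality,
\[
\operatorname{Cov}(U,\one_{G_x})\ge P(G_x)\,E[U(\omega^\circ)-U(\omega)].
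\]

Colour the clusters of $\omega^\circ$ red or blue by fair coins. Let $X$ and $Y$ be the red and the blue vertices of $\partial B_{Ln}$. If $X\con Y$ in $\omega$, then $U(\omega^\circ)-U(\omega)\ge1$. Given $\omega^\circ$ and the colours, (ii) and BK give
\[
\PP(X\con Y)\ge c\,\PP\big(\{X\con B_{2r}(x)\}\circ\{Y\con B_{2r}(x)\}\big).
\]
Suppose that two distinct clusters cross the annulus between $B_{2r}(x)$ and $\partial B_{2Ln}(x)$. They contain disjoint paths to $B_{2r}(x)$ from vertices of $\partial B_{Ln}$ lying in distinct clusters of $\omega^\circ$. These clusters get different colours with probability $1/2$. Hence
\[
\operatorname{Cov}(U,\one_{G_x})\ge c\,\pi_2(2r,2Ln).
\]
Sum over $N\ge c(n/r)^d$ points $x$ whose boxes $B_{3Lr}(x)$ are disjoint. The events $G_x$ are independent, so Cauchy--Schwarz bounds the sum of the covariances by $C\sqrt N$.
\end{proof}

Fix $b\in(0,1)$ and put $a=\min\{2b,d/2\}$. Call $r=2^k$, $k\ge0$, a \emph{record} if $r^b\pi(r)\ge2^{jb}\pi(2^j)$ for all $0\le j\le k$. The scale $1$ is a record, and there may be only finitely many. All records are $(b,K)$-regular for a single $K$.

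If $r$ is a record, $n\ge r$, and there is no record strictly between $r$ and $n$, then $\pi(n/2)\le C(r/n)^b\pi(r)$. By~\eqref{eq:qm} and a covering by boxes of radius $2r$, we then have, for each fixed $j$,
\begin{equation}\label{eq:gap}
\pi(jr,n)\le C_j(r/n)^b.
\end{equation}

\begin{prop}\label{prop:two}
For every record $r$ and every $n\ge r$, we have $\pi_2(4r,n)\le C(r/n)^a$.
\end{prop}

\begin{proof}
Doubles of records are $(b,C)$-regular; let $L$ be the corresponding constant. We may assume $n\ge4Lr$. Let $r'$ be the largest record not exceeding $n/(4L)$. By independence, BK, Proposition~\ref{prop:akn} and~\eqref{eq:gap},
\[
\pi_2(4r,n)\le\pi_2(4r,4Lr')\,\pi(4Lr',n)^2\le C(r/r')^{d/2}(r'/n)^{2b}.\qedhere
\]
\end{proof}

Theorem~\ref{thm:two} follows by taking $r=1$ and $b$ close to $1$.

\section{The renormalization process}\label{sec:ren}

We now show that the two-arm bound survives the addition of defects. The strategy is in the spirit of Kesten's stability of arm probabilities in the plane~\cite{Ke}.

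Choose $b<1$ such that $a=\min\{2b,d/2\}>s$, and fix $a'\in(s,a)$. Constants may now depend on $s$ and $M$. Let $\omega$ be the set of open edges under $P$. Let $\eta$ contain each edge of $\cD$ independently with probability $\varepsilon$. It suffices to show that, for small $\varepsilon$, the cluster of $o$ in $\omega\cup\eta$ is almost surely finite. When measuring distances, we identify each edge with one of its endpoints.

For $n\ge1$, call an edge $e$ \emph{$n$-relevant} if the following holds for some $\eta'\subset\eta\setminus\{e\}$. In $\omega\cup\eta'$ restricted to $B_n(e)$, the endpoints of $e$ lie in distinct clusters, and both clusters meet $\partial B_n(e)$. This event decreases with $n$, depends only on the edges in $B_n(e)$, and is independent of $\{e\in\eta\}$. Put
\[
t_n=\sup_eP(e\text{ is $n$-relevant}),\qquad\delta_n=\varepsilon n^st_n .
\]

We shall use the following observation. Let $\eta'\subset\eta$ be minimal such that, in $\omega\cup\eta'$, every vertex of a given set is joined to the boundary of a given box. Each $f\in\eta'$ is then pivotal for one of these connections. Hence $f$ is $r$-relevant whenever $B_r(f)$ lies in the box and avoids the set.

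In particular, suppose that $e$ is $n$-relevant and $n\ge16r$. Then $\eta'$ in the definition can be chosen so that
\begin{equation}\label{eq:min}
\text{every $f\in\eta'$ with $2r<|f-e|\le n/2$ is $r$-relevant.}
\end{equation}

The first lemma handles a bounded range of scales. The second handles the gap between consecutive records, which may be arbitrarily long.

\begin{lem}\label{lem:A}
For every record $r$ and every $n\ge r$,
\[
t_n\le Ct_r\big[(r/n)^a+(n/r)^s\delta_r\big].
\]
\end{lem}

\begin{proof}
We may assume $n\ge16r$. If $e$ is $n$-relevant, then it is $r$-relevant. By~\eqref{eq:min}, one of two further events occurs. Either $\omega$ has two distinct clusters crossing the annulus between $B_{4r}(e)$ and $\partial B_{n/2}(e)$, or some $f\in\eta$ with $2r<|f-e|\le n/2$ is $r$-relevant. Both events are independent of the edges in $B_r(e)$. Proposition~\ref{prop:two} bounds the probability of the first. The second has probability at most $C\varepsilon n^st_r$.
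\end{proof}

\begin{lem}\label{lem:B}
There is $\delta_*>0$ such that the following holds. If $r$ is a record with $\delta_r\le\delta_*$, $n\ge r$, and there is no record strictly between $r$ and $n$, then
\[
t_n\le Ct_r(r/n)^{2b}.
\]
\end{lem}

\begin{proof}
Assume $R=n/r\ge16$, and translate $e$ to the origin. For $i\in\Z^d$, put $V_i=B_{2r}(ri)$. Call $i$ \emph{central} if $|i|\le4$. Call it \emph{active} if some $r$-relevant edge $f\in\eta$ has $|f-ri|\le r$. Activity depends only on the edges in $V_i$, and has probability at most $C\delta_*$.

Let $I$ be the deterministic set of indices that are central or can be active. By the dimension assumption, $|I\cap B_k(i)|\le Ck^s$ for $k\ge1$. Since $2b>s$,
\begin{equation}\label{eq:sum}
\sup_i\sum_{j\in I}(1+|i-j|)^{-2b}\le C.
\end{equation}

Suppose that $e$ is $n$-relevant, and take $\eta'$ as in~\eqref{eq:min}. There are two disjoint self-avoiding paths in $\omega\cup\eta'$ from the endpoints of $e$ to $\partial B_{n/2}$. Each edge of $\eta'$ on them lies in a central or active box.

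Decompose each path as follows. Start with $i_0=0$. From its last visit to $V_{i_k}$, follow the path until it is in a central or active box not yet listed, and call the index of that box $i_{k+1}$. This segment may be empty. If the path ends first, let $i_{k+1}$ be such that $ri_{k+1}$ is nearest to its endpoint, and stop. No segment uses an edge in a central or active box. Hence all segments are open in $\omega$.

The last index has norm at least $R/4$. So there is a first $k\ge0$ with
\[
|i_{k+1}-i_k|\ge\frac R{8(k+1)^2}.
\]
Retain the list $i_1,\dots,i_k$ and the first $k+1$ segments. By~\eqref{eq:gap}, a connection in $\omega$ between two listed boxes $V_i$ and $V_j$ has probability at most $C(1+|i-j|)^{-2b}$. The last retained segment gives an arm from $V_{i_k}$, of probability at most $C((k+1)^2/R)^b$.

Now fix the two lists, of lengths $k$ and $k'$. The segments occur disjointly, using no edge in $V_0$ or in a listed box. They are thus independent of the event that $e$ is $r$-relevant and all listed noncentral boxes are active.

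Among those boxes, at least $c(k+k')-C$ are pairwise disjoint, and all are disjoint from $B_r$. So, given $\theta>0$, we can fix $\delta_*$ such that this event has probability at most $C_\theta t_r\theta^{k+k'}$. By BK and~\eqref{eq:sum}, summing over the lists gives
\[
t_n\le C_\theta t_r\Big(\sum_{k\ge0}(C\theta)^k\,C(k+1)^{2b}R^{-b}\Big)^2 .
\]
The series converges for small $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $R$ be a large constant, and take $\varepsilon\le R^{-s-a}$ small. We show by induction that $t_r\le r^{-a'}$ at every record. This is clear for $r=1$.

Suppose that it holds at the record $r$, so that $\delta_r\le\varepsilon$. Let $r'$ be the largest record not exceeding $Rr$. Let $r''>Rr$ be the next record, with $r''=\infty$ if there is none. Lemma~\ref{lem:A} gives $t_{r'}\le Ct_r(r/r')^a$. Hence $\delta_{r'}\le C\varepsilon\le\delta_*$, and Lemma~\ref{lem:B} gives
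\[
t_n\le C't_r(r/n)^a\qquad\text{for all finite }n\in[r',r''],
\]
with $C'$ independent of $R$. Choosing $R$ so that $C'R^{a'-a}\le1$ closes the induction. For $r\le n\le r'$ we have $t_n\le t_r\le R^{a'}n^{-a'}$. Altogether,
\[
t_n\le Cn^{-a'}\qquad\text{for all }n\ge1 .
\]

Since $a'>s$, the sum of $t_{|e|/2}$ over $e\in\cD$ with $|e|\ge2$ is finite. By the Borel--Cantelli lemma, there is almost surely a $k\ge2$ such that no $e\in\cD$ with $|e|\ge k$ is $(|e|/2)$-relevant.

Suppose that $o\con\infty$ in $\omega\cup\eta$. For large $N$, take a minimal $\eta'\subset\eta$ such that $\omega\cup\eta'$ joins $o$ to $\partial B_{2N}$. By the observation preceding~\eqref{eq:min}, $\eta'$ has no edge with $k\le|e|\le N$. Thus $\omega$ itself joins $B_k$ to $\partial B_N$ for every large $N$, and so has an infinite cluster. This event has probability zero, by~\cite{Le,WY} or Remark~\ref{rem:theta}. The theorem follows with $q=p_c+\varepsilon(1-p_c)$.
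\end{proof}

\end{document}
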